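# A Larsen–Lunts measure in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a birational motivic measure in every characteristic, without resolution of singularities or weak factorization. Over every field of characteristic $p$, we deduce that Kapranov's motivic zeta function can be irrational and that the class of the affine line is a zero divisor. We also show that, over any field, every higher $K$-group of varieties has infinite rank.

## 1. Introduction

Let $K_0(\mathrm{Var}_k)$ be the Grothendieck ring of varieties, and put $\mathbb L=[\mathbb A^1]$. Let $K_0^{\rm uh}(\mathrm{Var}_k)$ be the quotient that identifies the source and target of each universal homeomorphism [NS]. Kapranov [Ka] asked whether
$$\zeta_X(T)=\sum_{n\ge0}[\mathrm{Sym}^nX]\,T^n$$
is always rational. Over a finite field, this would lift Dwork's theorem to the Grothendieck ring.

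### Previous results

In characteristic zero, Larsen and Lunts [LL1] used weak factorization to prove that stable birational type is a motivic measure. Their measure underlies three further results.

* The series $\zeta_X$ can be irrational [LL1, LL2]. For recent extensions see [Sh, Bu].
* The ring is not a domain [Po], and $\mathbb L$ is a zero divisor [Bo].
* A variety with finitely many rational curves is determined, up to piecewise isomorphism, by its class [LSe].

To our knowledge, the characteristic $p$ versions have remained open, except that zero divisors are known over fields that are not separably closed (see [Na]). Joshi [Jo] found zero divisors in the ring defined by blow-up relations, which is not known to equal $K_0(\mathrm{Var}_k)$, and left open whether $\mathbb L$ is a zero divisor. Lin and Shinder [LSh] constructed relations $\mathbb L([X]-[Y])=0$ in characteristic $p$; the difficulty is to prove $[X]\ne[Y]$. The recent measures of Annala, Satriano and Sundbo [AnSS] are conditional on a form of resolution of singularities.

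### New results

Let $k$ be algebraically closed. For irreducible $X$, let $F_X$ be the perfect closure of $k(X)$. Call $X$ and $Y$ *inseparably birational* if $F_X\cong F_Y$ over $k$. The words "uniruled" and "unirational" allow inseparable parametrizations.

Let $\mathcal Q$ be the category of varieties $X'/G$, where $X'$ is smooth, irreducible and projective and $G\subset\mathrm{Aut}(X')$ is finite. All morphisms are allowed. Let $S$ be the class of dominant morphisms whose reduced geometric generic fibre is irreducible and unirational. Put $\mathcal C=\mathcal Q[S^{-1}]$. Since $S$ is stable under products with objects of $\mathcal Q$, the isomorphism classes $\langle X\rangle$ in $\mathcal C$ form a commutative monoid $\mathbf B$.

**Theorem A.** *There is a unique ring homomorphism $\mu:K_0^{\rm uh}(\mathrm{Var}_k)\to\mathbb Z[\mathbf B]$ with $\mu[X]=\langle X\rangle$ for $X\in\mathcal Q$. It kills $\mathbb L$. If $X,Y\in\mathcal Q$ are not uniruled and $\langle X\rangle=\langle Y\rangle$, then $X$ and $Y$ are inseparably birational.*

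**Theorem B.** *Let $k$ be any field of characteristic $p$. Let $X$ be smooth, projective and geometrically connected, with $H^{2j}_{\text{ét}}(X_{\bar k},\mathbb Q_p)\neq0$ for some $j>0$. Then $\zeta_X$ is irrational. More precisely, its image under some homomorphism from $K_0(\mathrm{Var}_k)$ to a field is irrational.*

This applies to $E\times E$ for an ordinary elliptic curve $E/\mathbb F_p$. So Kapranov's question has a negative answer over every field of characteristic $p$, including finite fields.

**Theorem C.** *For every field $k$ of characteristic $p$, the class $\mathbb L$ is a zero divisor in $K_0(\mathrm{Var}_k)$ and in $K_0^{\rm uh}(\mathrm{Var}_k)$.*

**Theorem D.** *Let $k$ be algebraically closed, and suppose $[X]=[Y]$ in $K_0^{\rm uh}(\mathrm{Var}_k)$. Then the non-uniruled components of maximal dimension of $X$ and $Y$ correspond bijectively, up to inseparable birational equivalence. If $X$ contains only finitely many rational curves, then $X$ and $Y$ have finite partitions into locally closed subvarieties $X_i,Y_i$ with isomorphic perfections.*

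The construction also applies to the higher $K$-groups of varieties of Campbell and Zakharevich [CZ]. Nontrivial classes were found in [CWZ]. Braunling and Groechenig [BG] obtained classes of infinite order from the higher $K$-groups of number rings, which have positive rank only in odd degrees.

**Theorem E.** *For every field $k$ and every $n\ge1$, the space $K_n(\mathrm{Var}_k)\otimes\mathbb Q$ is infinite-dimensional.*

Our measure is coarser than stable birational type. We do not determine $K_0(\mathrm{Var}_k)/(\mathbb L)$, or decide whether $K_0\to K_0^{\rm uh}$ is injective.

### Method

We follow the idea of Campbell and Zakharevich [CZ]: treat $Z\hookrightarrow X\leftarrow X\setminus Z$ as an exact sequence, and argue by dévissage along the dimension filtration. The usual construction of a measure assigns values to smooth projective varieties and then checks relations, which requires weak factorization. We instead construct an exact functor on all varieties, so the relations hold automatically. Dévissage reduces the finiteness of this functor to a computation on $\mathcal Q$, and de Jong's theorem suffices for that reduction.

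The computation uses a flow of the kind introduced by Berkovich [Be] and Thuillier [Thu]. The category $\mathcal C$ is modelled on those of Kahn and Sujatha [KSu]. Hrushovski and Kazhdan [HK] used valuations to study $K_0(\mathrm{Var}_k)$ in characteristic zero.

## 2. Coefficient systems

In Sections 2–6, $k$ is algebraically closed. Field embeddings are $k$-linear, $K^{\rm pf}$ is the perfect closure of $K$, and $q$ denotes a power of the characteristic exponent. A *function field* means a field of the form $F_X$. A perfect intermediate field of $F_X/k$ is again a function field.

We use de Jong's theorem [dJ, Theorem 7.3] in the following form.

**(dJ)** *For every irreducible projective variety $Z$, there are $X\in\mathcal Q$ and a surjective morphism $X\to Z$ inducing $F_Z\cong F_X$.*

Call an extension $K\subset K'$ of perfect fields *unirational* if $K$ is algebraically closed in $K'$ and $K'$ embeds over $K$ in some $\bar K(t_1,\dots,t_m)^{\rm pf}$. A dominant morphism $X\to Y$ in $\mathcal Q$ lies in $S$ exactly when $F_Y\subset F_X$ is unirational.

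Let $\mathcal P$ be the category of projective varieties, possibly reducible. For a presheaf $\Phi$ of abelian groups on $\mathcal P$ and a perfect field $K$, put
$$\Phi(K)=\operatorname*{colim}_{(Y,\ y\in Y(K))}\Phi(Y).$$
This colimit is filtered, and its formation commutes with directed unions of fields. Call $\Phi$ *admissible* if $\Phi(K)\to\Phi(K')$ is bijective for every unirational extension.

**Lemma 2.1.** *Every presheaf $\Psi$ on $\mathcal C$, regarded as a presheaf on $\mathcal Q$, extends functorially to an admissible presheaf $\Phi$ on $\mathcal P$. For $X\in\mathcal Q$, the map $\Psi(X)=\Phi(X)\to\Phi(F_X)$ is bijective.*

*Proof.* Take the right Kan extension along the full inclusion $\mathcal Q\subset\mathcal P$.

Let $F$ be a function field. By (dJ), each pair $(Y,y\in Y(F))$ receives a morphism from a pair $(X,x)$ with $X\in\mathcal Q$ and $x$ inducing $F_X\cong F$. Morphisms between pairs of the latter kind lie in $S$. Hence $\Phi(F)=\Psi(X)$.

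It also follows that every unirational extension of function fields is induced by a morphism in $S$. So $\Phi$ inverts these extensions.

Now let $K\subset K'\subset\bar K(t_1,\dots,t_m)^{\rm pf}$ be any unirational extension. Each function field $F_0\subset K'$ lies in $\bar F_1(t_1,\dots,t_m)^{\rm pf}$ for some function field $F_1\subset K$. Put $F'=F_0F_1$. Then $F'\cap K\subset F'$ is a unirational extension of function fields. The extension $K\subset K'$ is the directed union of these. ∎

## 3. Sheaves on Berkovich spaces

Give $k$ the trivial absolute value. A point $x$ of $X^{\rm an}$ is a scheme point $\xi\in X$ together with an absolute value on $k(\xi)$ that is trivial on $k$. The space $X^{\rm an}$ is locally compact Hausdorff, and it is compact when $X$ is proper [Be, §3.5]. Let $\mathcal H(x)$ be the completion of $k(\xi)$. Let $\kappa(x)$ be the perfect closure of the residue field of $\mathcal H(x)$.

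Suppose $f=(f_0,\dots,f_N)$ are regular functions without common zero on an open set $U\subset X$, and fix $q$. For $x\in U^{\rm an}$, scale $f(x)$ to have maximum norm $1$, reduce it, and take $q$-th roots. This gives a point $s(x)\in\mathbb P^N(\kappa(x))$. Call $s$ a *basic section*. Every point of $\mathbb P^N(\kappa(x))$ is the value of a basic section.

**Lemma 3.1.** *If $s,s'$ are basic sections and $Z\subset\mathbb P^N\times\mathbb P^{N'}$ is closed, then the condition $(s(x),s'(x))\in Z$ is open in $x$.*

*Proof.* We may assume that $s,s'$ are given by $f,f'$ and the same $q$. A bihomogeneous polynomial $R$ of bidegree $(a,b)$ vanishes at $(s(x),s'(x))$ exactly when
$$|R^{(q)}(f,f')(x)|<\|f(x)\|^a\,\|f'(x)\|^b.$$
Here $R^{(q)}$ is obtained by raising the coefficients of $R$ to the $q$-th power. ∎

For $Y\subset\mathbb P^N$, let $\underline Y$ be the sheaf on $X^{\rm an}$ of functions $x\mapsto y(x)\in Y(\kappa(x))$ that are locally basic sections. Lemma 3.1, applied to $Y$ and to the diagonal, shows that its stalk at $x$ is $Y(\kappa(x))$. Applied to graphs, the lemma shows that $\underline Y$ is functorial in $Y\in\mathcal P$.

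For a presheaf $\Phi$ on $\mathcal P$, define the sheaf
$$\Phi_X=\operatorname{coker}\Big(\bigoplus_{g:Y\to Y'}\Phi(Y')\otimes\mathbb Z[\underline Y]\xrightarrow{\,g^*\otimes1-1\otimes g_*\,}\bigoplus_Y\Phi(Y)\otimes\mathbb Z[\underline Y]\Big).$$
Its stalk at $x$ is $\Phi(\kappa(x))$.

A morphism $g:X_1\to X$ pulls back basic sections. It therefore induces a map $g^*\Phi_X\to\Phi_{X_1}$, given on stalks by the inclusions of residue fields. This map is an isomorphism when $g$ is an immersion or a universal homeomorphism. In the latter case $g^{\rm an}$ is a proper bijection, hence a homeomorphism.

If $X$ is projective, its projective coordinates define a tautological section of $\underline X$. This gives a map, natural in $X$,
$$\Phi(X)\longrightarrow H^0(X^{\rm an},\Phi_X).\tag{1}$$

## 4. Acyclicity of finite quotients

For irreducible $X$, let $\eta\in X^{\rm an}$ be the trivial absolute value on $k(X)$. Thus $\kappa(\eta)=F_X$.

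**Theorem 4.1.** *Let $X\in\mathcal Q$ and let $\Phi$ be admissible. Then $H^i(X^{\rm an},\Phi_X)=0$ for $i>0$. Taking the germ at $\eta$ gives an isomorphism $H^0(X^{\rm an},\Phi_X)\cong\Phi(F_X)$.*

*Proof.* Write $\pi:X'\to X=X'/G$.

**Step 1: a flow on $X'$.** Let $U=\operatorname{Spec}A\subset X'$ be a nonempty affine open set with étale coordinates $z_1,\dots,z_n$. Let $U^\circ\subset U^{\rm an}$ be the compact set where $|a|\le1$ for all $a\in A$. It consists of the points whose centre lies in $U$. Since $X'$ is proper, finitely many such sets cover $X'^{\rm an}$.

The completion of $A\otimes_kA$ along the diagonal is $A[[u_1,\dots,u_n]]$. Here $u_i=1\otimes z_i-z_i\otimes1$, and $A$ acts through the first factor. Expand $f\in A\otimes A$ as $\sum f_\alpha u^\alpha$. For $x\in U^\circ$ and $0\le r<1$, put
$$|f|_{\gamma(x,r)}=\max_\alpha|f_\alpha(x)|\,r^{|\alpha|}.$$
This is pulled back from a Gauss norm, so it is a multiplicative seminorm. It is continuous in $(x,r)$, since the terms with $|\alpha|\ge N$ are at most $r^N$.

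A change of coordinates substitutes for the $u_i$ power series over $A$ without constant term. Such a substitution cannot increase the seminorm, so by symmetry it preserves it. The formula is also compatible with shrinking $U$ around the centre of $x$. We obtain a continuous map
$$\gamma:X'^{\rm an}\times[0,1)\longrightarrow(X'\times X')^{\rm an}.$$
It is $G$-equivariant because it does not depend on coordinates. Put $H_r=\mathrm{pr}_2\circ\gamma(\cdot,r)$. We claim the following.

* **(a)** We have $\mathrm{pr}_1\gamma(x,r)=x$, and $\gamma(\cdot,0)$ is the diagonal.
* **(b)** We have $H_r(\eta)=\eta$, and the two projections induce the same embedding $\kappa(\eta)\to\kappa(\gamma(\eta,r))$.
* **(c)** Given a neighbourhood $W$ of $\eta$, the image of $H_r$ lies in $W$ for $r$ close to $1$.
* **(d)** The field $\kappa(\gamma(x,r))$ embeds over $\kappa(x)$ in some $\kappa(x)(t_1,\dots,t_m)^{\rm pf}$.

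Property (a) is immediate. Property (b) follows from $|1\otimes a-a\otimes1|\le r<1$ for $a\in A$.

For (c), let $0\ne a\in A$ and write $1\otimes a=\sum a_\alpha u^\alpha$. The Taylor series of $a$ is nonzero at every closed point of $U$. So for some $N$, the $a_\alpha$ with $|\alpha|\le N$ generate the unit ideal. Therefore
$$r^N\le|a(H_r(x))|\le1\qquad\text{for all }x\in U^\circ.$$
This proves (c), because finitely many conditions $|a|>1-\epsilon$ define a basic neighbourhood of $\eta$ in $U^\circ$.

For (d), polynomials in the $u_i$ are dense because $r<1$. Hence $\mathcal H(\gamma(x,r))$ embeds isometrically in the completion of $\mathcal H(x)(u_1,\dots,u_n)$ for the Gauss norm of radius $r$. (For $r=0$ it equals $\mathcal H(x)$.) Adjoining one variable with a Gauss norm either leaves the residue field unchanged or adjoins one transcendental element to it. This proves (d).

**Step 2: descent to $X$.** The group $G$ is transitive on the fibres of $\pi^{\rm an}$. If $x=\pi(x')$ and $D\subset G$ is the stabilizer of $x'$, then
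$$\kappa(x')^D=\kappa(x).\tag{2}$$
Both statements follow from the theorem on decomposition groups [Bou, V, §2], applied first to coordinate rings and then to valuation rings. That theorem says that the residue extension is normal and that the decomposition group surjects onto its automorphism group. Taking perfect closures gives (2).

A continuous surjection of compact Hausdorff spaces is a quotient map. So $(\pi\times\pi)\circ\gamma$ descends to a continuous map
$$\bar\gamma:X^{\rm an}\times[0,1)\to(X\times X)^{\rm an}.$$
It again satisfies (a), (b) and (c).

Put $y'=\gamma(x',r)$ and $y=\bar\gamma(x,r)$, so that $\kappa(x)\subset\kappa(y)\subset\kappa(y')$. The group $D$ fixes $y'$. It acts on $\kappa(y')$ compatibly with its action on $\kappa(x')$, and it acts trivially on $\kappa(y)$.

By (d), an element of $\kappa(y)$ algebraic over $\kappa(x)$ lies in $\kappa(x')$. It is $D$-invariant, so by (2) it lies in $\kappa(x)$. Together with (d), this shows that *the extension $\kappa(x)\subset\kappa(y)$ is unirational*.

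**Step 3: cohomology.** Let $\rho,H:X^{\rm an}\times[0,1)\to X^{\rm an}$ be $\mathrm{pr}_1\bar\gamma$ and $\mathrm{pr}_2\bar\gamma$. By (a), $\rho$ is the projection. There are maps of sheaves
$$\rho^*\Phi_X\longrightarrow\bar\gamma^*\Phi_{X\times X}\longleftarrow H^*\Phi_X.$$
By Step 2 and admissibility, the first is an isomorphism on stalks. We obtain a map $\theta:H^*\Phi_X\to\rho^*\Phi_X$.

Consider the endomorphisms $\theta_rH_r^*$ of $H^i(X^{\rm an},\Phi_X)$. For $r_0<1$, pullback gives an isomorphism [KS, §2.7]
$$H^i(X^{\rm an},\Phi_X)\cong H^i(X^{\rm an}\times[0,r_0],\rho^*\Phi_X).$$
Restriction to any slice is its inverse. Hence $\theta_rH_r^*$ is independent of $r$. By (a), it is the identity.

By (c), a class that vanishes near $\eta$ is therefore zero. Every class of positive degree vanishes near $\eta$, and so does every section with zero germ there.

Finally, represent a germ at $\eta$ by a section $\sigma$ on a neighbourhood $W$. For $r$ close to $1$, the section $\theta_rH_r^*\sigma$ is defined on all of $X^{\rm an}$. By (b), it has the given germ. ∎

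## 5. The exact functor and its dévissage

Let $\mathcal M$ be the abelian category of functors $\mathcal C\to\mathrm{Ab}$. The objects $\Lambda_X=\mathbb Z[\mathcal C(X,-)]$ are projective. Call a finite direct sum of them *free*. Let $\mathrm{Perf}\subset D(\mathcal M)$ consist of the complexes quasi-isomorphic to bounded complexes of free objects. It is a triangulated subcategory.

**Lemma 5.1.** *The rank $\operatorname{rk}\bigoplus\Lambda_{X_i}=\sum\langle X_i\rangle$ is well defined. Its alternating sum defines a homomorphism $\chi:K_0(\mathrm{Perf})\to\mathbb Z[\mathbf B]$.*

*Proof.* For an endomorphism $a$ of $X$ in $\mathcal C$, let $\operatorname{tel}(a)$ be the colimit of
$$\mathcal C(-,X)\xrightarrow{a}\mathcal C(-,X)\xrightarrow{a}\cdots$$
in presheaves of sets. For $f:X\to Y$ and $g:Y\to X$, the map $f$ induces an isomorphism $\operatorname{tel}(gf)\cong\operatorname{tel}(fg)$.

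Extend $a\mapsto[\operatorname{tel}(a)]$ linearly and sum over the diagonal entries of a matrix. This defines a trace on endomorphisms of free objects, with $\operatorname{tr}(uv)=\operatorname{tr}(vu)$. It takes values in the free abelian group on isomorphism classes of presheaves. The trace of the identity of $\bigoplus\Lambda_{X_i}$ is $\sum[\mathcal C(-,X_i)]$. By Yoneda's lemma, this determines the rank.

A quasi-isomorphism of bounded free complexes has a contractible cone, whose even and odd parts are isomorphic. So $\chi$ is well defined on objects. It is additive on cones. ∎

For $Q\in\mathcal C$, let $\Phi^Q$ be the admissible extension of $\mathbb Z[\mathcal C(-,Q)]$ from Lemma 2.1. For any variety $X$, define a complex $M(X)$ in $\mathcal M$ by
$$M(X)(Q)=\Gamma_c\big(X^{\rm an},\,\mathcal G^\bullet\Phi^Q_X\big),$$
where $\mathcal G^\bullet$ is the Godement resolution. It has three properties.

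1. For $Z\subset X$ closed, there is an exact triangle $M(X\setminus Z)\to M(X)\to M(Z)\to$. This is the usual triangle for compact supports.
2. Universal homeomorphisms induce isomorphisms on $M$.
3. For $X\in\mathcal Q$, the map (1) gives a natural quasi-isomorphism $\Lambda_X\to M(X)$. This is Theorem 4.1 combined with Lemma 2.1.

**Proposition 5.2 (dévissage).** *For every variety $X$, the complex $M(X)$ lies in $\mathrm{Perf}$. If $X_1,\dots,X_s$ are the components of dimension $d=\dim X$, then in $K_0^{\rm uh}(\mathrm{Var}_k)$ we have*
$$[X]=\sum_{j=1}^s[Q_j]+\sum_l\pm[Q'_l],\tag{3}$$
*with $Q_j,Q'_l\in\mathcal Q$, $F_{Q_j}\cong F_{X_j}$ and $\dim Q'_l<d$.*

*Proof.* Use induction on $d$. Apply (dJ) to a projective model of each $X_j$. After shrinking, we get disjoint open sets $U_j\subset X$, dense in $X_j$, and universal homeomorphisms $V_j\to U_j$ with $V_j$ dense open in some $Q_j\in\mathcal Q$. The complements $Q_j\setminus V_j$ and $X\setminus\bigcup U_j$ have dimension less than $d$. Both claims follow from properties 1–3 and the scissor relations. ∎

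Define $\mu[X]=\chi(M(X))$. By properties 1–3, this is an additive map on $K_0^{\rm uh}(\mathrm{Var}_k)$ with $\mu[X]=\langle X\rangle$ for $X\in\mathcal Q$. By (3), these classes generate the group, and $\mathcal Q$ is closed under products. Hence $\mu$ is unique and multiplicative. Since $\mathbb P^1\to\operatorname{Spec}k$ lies in $S$, we have $\mu(\mathbb L)=0$.

## 6. What the measure detects

### Non-uniruled subfields

A variety $X$ is not uniruled exactly when, for every field $L\supset k$, every embedding $F_X\to L(t)^{\rm pf}$ has image in $L^{\rm pf}$ (see [Ko, IV.1.3]). We then call $F_X$ *non-uniruled*. By induction, the same property holds with several variables.

This property is preserved by composita and algebraic extensions. So every function field $F$ has a largest non-uniruled perfect subfield $c(F)$: take one of maximal transcendence degree, and pass to its algebraic closure in $F$.

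The following proposition completes the proof of Theorem A.

**Proposition 6.1.** *If $\langle X\rangle=\langle X_1\rangle$, then $c(F_X)\cong c(F_{X_1})$.*

*Proof.* For an irreducible non-uniruled projective variety $Y$, define a presheaf on $\mathcal P$ by
$$\Theta^Y(Z)=\mathbb Z[\mathrm{Mor}(Z,Y)]/\langle\text{non-surjective morphisms}\rangle.$$
Then $\Theta^Y(K)=\mathbb Z[\mathrm{Hom}(F_Y,K)]$, so $\Theta^Y$ is admissible. By Theorem 4.1,
$$R_X(F_Y):=\mathbb Z[\mathrm{Hom}(F_Y,F_X)]=H^0(X^{\rm an},\Theta^Y_X)$$
is contravariant in $X$ for all morphisms of $\mathcal Q$. A dominant morphism acts through the inclusion of function fields. In particular, morphisms in $S$ act bijectively.

Let $\mathcal R_d$ be the category of non-uniruled function fields of transcendence degree $d$, with embeddings as morphisms. A surjection $Y\to Y'$ of $d$-dimensional models maps proper closed subsets to proper closed subsets. So it induces a map $\Theta^Y\to\Theta^{Y'}$.

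Any two models of a field are dominated by a third, and every morphism of $\mathcal R_d$ comes from a surjection of models. Thus $X\mapsto R_X$ is a functor from $\mathcal C^{\rm op}$ to presheaves on $\mathcal R_d$.

Put $F=c(F_X)$ and $F_1=c(F_{X_1})$. We have shown that
$$\mathbb Z[\mathrm{Hom}(-,F)]\cong\mathbb Z[\mathrm{Hom}(-,F_1)]$$
on every $\mathcal R_d$. In particular $F$ and $F_1$ embed in each other, so they belong to the same $\mathcal R_d$.

By Yoneda's lemma, $\mathrm{id}_F$ is an integral linear combination of composites $F\to F_1\to F$. One of these composites must be the identity. Its second map is then a surjective field embedding. ∎

### Cohomology of slope zero

Assume $\operatorname{char}k=p$. Let $\Psi^i(X)$ be the slope-zero part of the rigid cohomology $H^i_{\rm rig}(X)$. We use three known facts.

* On smooth varieties, rigid cohomology is finite-dimensional, and Frobenius is bijective with slopes $\ge0$. It satisfies the Künneth formula, $\mathbb A^1$-invariance and finite étale Galois descent. Cohomology supported on a nowhere dense closed set has slopes $\ge1$ [Es; CL].
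* For proper $X$, the part of slope $<1$ is functorially $H^i(X,W\mathcal O_X)\otimes\mathbb Q$ [BBE, Theorem 1.1]. Since $W\mathcal O_{X'/G}=(\pi_*W\mathcal O_{X'})^G$, this gives $\Psi^i(X'/G)=\Psi^i(X')^G$.
* For smooth projective $X$, we have $\dim\Psi^i(X)=\dim H^i_{\text{ét}}(X,\mathbb Q_p)$ [Il, II.5].

For $X\in\mathcal Q$, put $P_X(t)=\sum_i\dim\Psi^i(X)\,t^i$.

**Proposition 6.2.** *The rule $\langle X\rangle\mapsto P_X$ defines a monoid homomorphism $\mathbf B\to1+t\mathbb Z[[t]]$.*

*Proof.* Multiplicativity follows from the Künneth formula. It remains to show that $\Psi^i$ inverts $S$.

On smooth varieties, $\Psi^i$ inverts dense open immersions. It also inverts universal homeomorphisms, since these factor a power of Frobenius. So setting $h(F_U)=\Psi^i(U)$ for smooth $U$ defines a functor $h$ on function fields. It satisfies
$$h(F(t)^{\rm pf})=h(F),\qquad h(F)=h(L)^{\mathrm{Gal}(L/F)}$$
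for finite Galois $L/F$. Consequently $h$ sends all embeddings to injections. Also, restriction identifies $\Psi^i(X)$ with $h(F_X)$ for $X\in\mathcal Q$.

Let $F\subset F'$ be unirational. Choose a finite Galois extension $L/F$ with $F'\subset L(t_1,\dots,t_m)^{\rm pf}$. The injections
$$h(L)\to h(F'L)\to h(L(t_1,\dots,t_m)^{\rm pf})$$
have bijective composite, so the first is bijective. Since $F$ is algebraically closed in $F'$, we have $\mathrm{Gal}(F'L/F')=\mathrm{Gal}(L/F)$. Taking invariants gives $h(F)=h(F')$. ∎

## 7. Proofs of Theorems B and D

*Proof of Theorem B.* By base change, we may assume that $k$ is algebraically closed. As in [LL1], we use Hankel determinants.

The group $\Gamma=1+t\mathbb Z[[t]]$ is torsion-free, so the group ring $\mathbb Z[\Gamma]$ is a domain. Since $\mathrm{Sym}^nX\in\mathcal Q$, Theorem A and Proposition 6.2 give a ring homomorphism sending $[\mathrm{Sym}^nX]$ to the basis element $[g_n]$, where $g_n=P_{\mathrm{Sym}^nX}$.

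Put $V=\bigoplus_{i>0}\Psi^i(X)$. By the Künneth formula, $g_n$ is the Poincaré polynomial of $\bigoplus_{j\le n}\mathrm{Sym}^jV$, with symmetric powers taken in the graded sense. All these powers are nonzero, because $V$ has a nonzero even part.

Let $e_n$ be the lowest degree occurring in $\mathrm{Sym}^{n+1}V$. The sequence $e_n$ is strictly increasing, because $\mathrm{Sym}^{j+1}V$ is a quotient of $V\otimes\mathrm{Sym}^jV$. So $g_n$ converges $t$-adically to some $g\in\Gamma$, and
$$g_n/g=1-c_nt^{e_n}+\cdots,\qquad c_n>0.\tag{4}$$

For $m,n\ge0$, consider
$$\det\big([g_{n+i+j}]\big)_{0\le i,j\le m}=\sum_\sigma\operatorname{sgn}(\sigma)\Big[\prod_ig_{n+i+\sigma(i)}\Big].$$
The permutation $\sigma(i)=m-i$ contributes $\pm[g_{n+m}^{m+1}]$. For every other permutation, $a=\min_i(i+\sigma(i))$ is less than $m$. By (4), its product first differs from $g^{m+1}$ in degree $e_{n+a}<e_{n+m}$. So that product is not $g_{n+m}^{m+1}$.

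Thus every one of these determinants is nonzero. A rational series over a field satisfies a linear recurrence, which forces such determinants to vanish for large $m$ and $n$. Hence $\sum[g_n]T^n$ is irrational over $\operatorname{Frac}\mathbb Z[\Gamma]$. ∎

*Proof of Theorem D.* The virtual Poincaré polynomial factors through $K_0^{\rm uh}$ [NS, Proposition 4.1]. Its degree and leading coefficient show that $X$ and $Y$ have the same dimension $d$ and the same number of $d$-dimensional components.

Apply $\mu$ to (3), followed by the map $\langle Q\rangle\mapsto c(F_Q)$ of Proposition 6.1. If $Q$ is uniruled, then $c(F_Q)$ has transcendence degree less than $\dim Q$. So the terms of transcendence degree $d$ are exactly the fields $F_{X_j}$ with $X_j$ non-uniruled. This proves the first claim.

Suppose $X$ has finitely many rational curves. If $d\ne1$, none of its $d$-dimensional components is uniruled. If $d=1$, all uniruled components of $X$ and $Y$ are rational. In either case, counting components shows that all the $d$-dimensional components can be matched up to inseparable birational equivalence.

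Matched components have dense open subsets with isomorphic perfections, and these subsets have equal classes in $K_0^{\rm uh}$. Remove them and use induction on $d$. ∎

## 8. Proof of Theorem C

The next relation comes from the geometry of elliptic quintics, used for this purpose by Shinder–Zhang [SZ] and Lin–Shinder [LSh]. We include a characteristic-free proof, following Thaddeus's description of that geometry [Tha].

**Lemma 8.1.** *Let $C$ be a smooth projective curve of genus one over an infinite field $K$, with a line bundle $N$ of degree $5$. Then*
$$\mathbb L(\mathbb L+1)\big([C]-[\mathrm{Pic}^2_C]\big)=0\quad\text{in }K_0(\mathrm{Var}_K).$$

*Proof.* A morphism that is bijective on $K'$-points for every field extension $K'/K$ is a piecewise isomorphism. Below, "bijective" has this meaning. Put $C_2=\mathrm{Sym}^2C$.

The space $P=\mathbb P\,\mathrm{Ext}^1(N,\mathcal O)\cong\mathbb P^4$ contains $C$, embedded by $N$. A nonsplit extension is unstable exactly when $N(-D)\to N$ lifts to it for some effective $D$ of degree at most $2$. This means that its class lies in the span of $D$. So the unstable locus is the secant variety $\Sigma$.

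A point of $\Sigma\setminus C$ determines $D$ through its Harder–Narasimhan subbundle, which is unique and defined over the field of the point. The pairs $(\xi,D)$ with $D\in C_2$ and $\xi$ in the span of $D$ form a projective line bundle over $C_2$. Divisors of degree $3$ span planes, so the pairs with $\xi\in C$ are parametrized bijectively by $C\times C$. Hence
$$[\Sigma]=[C]+(\mathbb L+1)[C_2]-[C]^2.$$

Choose a $K$-point of $P\setminus\Sigma$. It gives a stable bundle $\mathcal E$ of rank $2$ and determinant $N$. By Atiyah's classification [At], there is only one such bundle over an algebraically closed field. The same holds over every $K'$, because the space of maps between two such bundles is then one-dimensional.

For effective $D$ of degree at most $2$, we have $h^0(\mathcal E(-D))=5-2\deg D$. Put $P'=\mathbb PH^0(\mathcal E)\cong\mathbb P^4$, and let $\Sigma'$ be the locus of sections having a zero. By stability, every zero divisor has degree at most $2$.

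The sections with two zeros, counted with multiplicity, are parametrized bijectively by $C_2$. The sections with a marked zero form a projective plane bundle over $C$. In this bundle, those with two zeros are parametrized by $C\times C$. Hence
$$[\Sigma']=[C_2]+(\mathbb L^2+\mathbb L+1)[C]-[C]^2.$$

A nowhere vanishing section presents $\mathcal E$ as an extension of $N$ by $\mathcal O$. The resulting morphism $P'\setminus\Sigma'\to P\setminus\Sigma$ is bijective, since $\mathcal E$ is unique and has only scalar automorphisms. So $[\Sigma]=[\Sigma']$, which says
$$\mathbb L[C_2]=\mathbb L(\mathbb L+1)[C].$$

Finally, $C_2\to\mathrm{Pic}^2_C$ is a smooth conic bundle. The norm of $\mathrm{pr}_1^*N$ along $C\times C\to C_2$ has odd degree $5$ on its fibres. The bundle is therefore Zariski locally trivial, and $[C_2]=(\mathbb L+1)[\mathrm{Pic}^2_C]$. ∎

**Lemma 8.2.** *There are non-isogenous elliptic curves $E,E'$ over $\bar{\mathbb F}_p$, with points $e,e'$ of order $5$, having the following property. Over any algebraically closed extension, every purely inseparable isogeny $E\to E$ sends $e$ to $\pm e$, and likewise for $(E',e')$.*

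*Proof.* Let $\mathcal K$ be a finite set of imaginary quadratic fields containing the endomorphism algebras of all ordinary elliptic curves over $\mathbb F_p$. Let $q=p^r$ with $r$ prime.

Every integer $a$ with $p\nmid a$ and $|a|\le2\sqrt q$ is the trace of an ordinary elliptic curve over $\mathbb F_q$ [Wa, Theorem 4.1]. The number of such $a$ with $a\equiv q+1\pmod 5$ tends to infinity with $r$. At most $12|\mathcal K|$ traces give an endomorphism algebra in $\mathcal K$, because Frobenius generates the $r$-th power of a prime above $p$.

For large $r$, we therefore find an ordinary $E/\mathbb F_q$ with a rational point $e$ of order $5$ and endomorphism algebra outside $\mathcal K$. Then $j(E)\notin\mathbb F_p$. So $j(E)$ generates $\mathbb F_q$, and the geometric automorphism group of $E$ is $\{\pm1\}$.

A purely inseparable endomorphism of degree $p^m$ is Frobenius followed by an isomorphism $E^{(p^m)}\cong E$. Hence $r\mid m$, and the endomorphism is, up to sign, a power of the $q$-Frobenius. It sends $e$ to $\pm e$.

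To obtain $E'$, add the endomorphism algebra of $E$ to $\mathcal K$ and repeat. ∎

*Proof of Theorem C.* For $a=1,2$, define abelian surfaces over $\bar{\mathbb F}_p$ by
$$A_a=(E\times E')/\langle(ae,e')\rangle.$$

*The surfaces are not inseparably birational over $\bar k$.* Suppose they were. There would be a purely inseparable dominant rational map $A_1\dashrightarrow A_2^{(q)}$ for all large $q$. Choose $q$ with $A_2^{(q)}=A_2$. Up to translation, the map is then a purely inseparable isogeny $A_1\to A_2$.

Since $E$ and $E'$ are not isogenous, it restricts to purely inseparable endomorphisms of the embedded curves $E$ and $E'$. The relation $e+e'=0$ in $A_1$ now gives $(\pm e,\pm e')\in\langle(2e,e')\rangle$, which is false. By Theorem A, $\langle A_1\rangle\ne\langle A_2\rangle$.

*A relation between their classes.* Both surfaces are $E$-torsors over $B=E'/\langle e'\rangle$, induced from the $\mathbb Z/5$-torsor $E'\to B$. The class of $A_1$ is killed by $5$, and the class of $A_2$ is twice that of $A_1$.

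Let $C$ be the generic fibre of $A_1$. The generic fibre of $A_2$ is then $\mathrm{Pic}^2_C$. The torsor $\mathrm{Pic}^5_C$ has a rational point, and by Tsen's theorem this point comes from a line bundle.

So Lemma 8.1 applies. Its relation spreads out over a dense open subset of $B$. The finitely many remaining fibres of both surfaces are isomorphic to $E$. Therefore
$$\mathbb L(\mathbb L+1)([A_1]-[A_2])=0$$
over $\bar{\mathbb F}_p$, and hence over some $\mathbb F_{p^m}$.

Regard $\mathbb F_{p^m}$-varieties as $\mathbb F_p$-varieties, and extend scalars to $k$. These operations are additive and commute with multiplication by $\mathbb L$. They turn $(\mathbb L+1)([A_1]-[A_2])$ into a class $\delta\in K_0(\mathrm{Var}_k)$ with $\mathbb L\delta=0$.

Over $\bar k$, each $A_a$ becomes a disjoint union of $m$ Frobenius twists of itself. Thus
$$\mu(\delta_{\bar k})=m\big(\langle A_1\rangle-\langle A_2\rangle\big)\ne0.$$
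So $\delta$ is nonzero, even in $K_0^{\rm uh}(\mathrm{Var}_k)$. ∎

## 9. Proof of Theorem E

Form $\mathcal C$ and $M$ over $\bar k$.

**A map on $K$-theory.** By [CZ, §7], $K(\mathrm{Var}_k)\simeq\Omega|S_\bullet\mathrm{Var}_k|$. A simplex of $S_\bullet\mathrm{Var}_k$ is a flag of closed subvarieties $X_i$, together with the differences $X_j\setminus X_i$.

The complexes $M(X_{\bar k})$ are strictly functorial for restriction to closed subvarieties and for extension by zero from open subvarieties. These two operations commute in cartesian squares. By property 1 and Proposition 5.2, $M$ sends each simplex, with its indexing reversed, to a simplex of the Waldhausen construction of the stable $\infty$-category $\mathrm{Perf}$. This gives a map $K(\mathrm{Var}_k)\to K(\mathrm{Perf})$.

For $n\ge1$, the Gillet–Waldhausen theorem identifies $K_n(\mathrm{Perf})$ with $K_n$ of the additive category of free objects. Apply the Dennis trace and Morita invariance of Hochschild homology [Mc]. We obtain
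$$K_n(\mathrm{Var}_k)\longrightarrow HH_n(\mathbb Z\mathcal C^{\rm op})=H_n(N^{\rm cy}\mathcal C^{\rm op};\mathbb Z),\tag{5}$$
where $N^{\rm cy}$ is the cyclic nerve.

**Detecting classes.** Let $A/k$ be an abelian variety for which $R=\mathrm{End}(A_{\bar k})\otimes\mathbb Q$ is commutative. For $X\in\mathcal Q$, consider the $R$-module
$$V(X)=\big(\mathrm{Mor}(X,A_{\bar k})/A(\bar k)\big)\otimes\mathbb Q=\big(A(F_X)/A(\bar k)\big)\otimes\mathbb Q.$$
The equality holds because rational maps from smooth varieties to $A$ extend, and $A(F_X)/A(\bar k(X))$ is torsion. Abelian varieties contain no rational curves, so $V$ inverts $S$. Also $V(A_{\bar k})=R$.

Applying $V$ to a simplex of the cyclic nerve gives a cycle $V_0\to\cdots\to V_n\to V_0$. Replace each $V_i$ by its colimit under iteration of the full cycle. As in Lemma 5.1, the induced maps become isomorphisms.

Forgetting the last arrow now defines a simplicial map to the nerve of the groupoid of $R$-modules. On homology, project to the component of the module $R$. Composing with (5) gives
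$$K_n(\mathrm{Var}_k)\longrightarrow H_n(R^\times;\mathbb Z).\tag{6}$$

**Constructing classes.** Let $G\subset\mathrm{End}(A)^\times$ be free abelian of rank $s$. The functor $I\mapsto\coprod_IA$ maps the CGW-category $\mathrm{FinSet}\wr G$ of [CZ, §5] to $\mathrm{Var}_k$. By the Barratt–Priddy–Quillen theorem, it gives a map $\pi_n^s(BG_+)\to K_n(\mathrm{Var}_k)$.

By property 3, its composite with $M$ is $I\mapsto\bigoplus_I\Lambda_A$. On $K$-theory, this is the assembly map to $K_n(\mathbb ZG)$, followed by the map induced by $G\to\mathrm{Aut}(\Lambda_A)$. The Dennis trace carries assembly to the Hurewicz map into the summand $H_n(G)\subset HH_n(\mathbb ZG)$ belonging to the identity element [LR].

After tensoring with $\mathbb Q$, the composite with (6) is therefore, up to sign, the natural map
$$\textstyle\bigwedge^n(G\otimes\mathbb Q)\longrightarrow\bigwedge^n(R^\times\otimes\mathbb Q).$$
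This map is injective. Hence $\dim K_n(\mathrm{Var}_k)\otimes\mathbb Q\ge\binom sn$.

**The rank $s$ is unbounded.** It suffices to find suitable $A$ over the prime field.

Over $\mathbb F_p$, there are absolutely simple ordinary abelian varieties of every dimension $g$ [HZ]. For these, $R$ is a CM field of degree $2g$ and $\mathrm{End}(A)$ is an order in $R$. So we can take $s=g-1$.

Over $\mathbb Q$, take $A=J_0(N)$ with $N$ prime. Then $R$ is the rational Hecke algebra, a product of totally real fields, and all endomorphisms are defined over $\mathbb Q$ [Ri]. The largest degree of these fields tends to infinity with $N$ [Se]. Dirichlet's unit theorem again gives unbounded $s$. ∎
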